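\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.1em}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dg}{^\circ}
\newcommand{\eps}{\varepsilon}
\title{Optimal Radius Ratio of Compact Packings\\ in Dimensions Three and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
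A ball packing of $\R^d$ is compact if its centers are the vertices of a triangulation whose edges join tangent balls. Zhang recently determined how close to equal the radii of a nonuniform compact packing of the plane can be. We prove that, for every $d\ge3$, the ratio of the smallest to the largest radius is at most $\sqrt2-1$. Equality occurs only in dimensions $3$, $4$, and $8$, and only for the close-packings, the $D_4$ packing, and the $E_8$ packing with their deep holes filled. These are also the only compact packings with ratio at least $0.414$. The packings considered may be aperiodic and may have infinitely many radii. The main step shows that a ball no larger than its neighbors is surrounded by a cross-polytope, or by an icosahedron when $d=3$. The icosahedral case propagates along the $600$-cell until it produces a ball that is too large. The proof uses no computer search.
\end{abstract}

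\section{Introduction}
Equal disks can be packed so that every gap is bounded by three mutually tangent disks. The analogous arrangement of equal balls does not exist in any higher dimension, because regular simplices do not fit around a face of codimension two. One may try to repair this defect by letting the radii vary. The alloy structures of Frank and Kasper~\cite{fk} do so approximately, with atoms of similar sizes. We determine how much variation is needed to do so exactly.

Let $\PP=\{\overline B(x_v,r_v):v\in V\}$ be a family of balls in $\R^d$ with disjoint interiors. We call $\PP$ \emph{compact} if there is a locally finite triangulation $\TT$ of $\R^d$ by Euclidean simplices whose vertices are the centers and whose edges all join tangent balls. The usual definition also asks that every tangency be an edge; we do not need this. We always assume
\begin{equation}\label{eq:bounded}
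0<\inf_v r_v\le\sup_v r_v<\infty,
\end{equation}
and we call $q(\PP)=\inf_v r_v/\sup_v r_v$ the \emph{radius ratio}.

In the plane, the search for nonuniform compact packings with large ratio goes back to Fejes T\'oth~\cite{ft}; see the survey~\cite[Section~4]{survey}. Kennedy~\cite{kennedy} found the admissible radii for two sizes, and Fernique, Hashemi, and Sizova~\cite{fhs} found them for three. Zhang~\cite{zhang} then proved, with computer assistance, that the optimum over all sets of radii is $0.65105\ldots$, as conjectured in~\cite{cz}.

The results in higher dimensions fix the number of sizes. Fernique~\cite[Theorem~1]{two} proved that the compact packings of $\R^3$ with two sizes are, up to similarity, the close-packings of unit balls with a ball of radius $\sqrt2-1$ in each octahedral hole. For three sizes he found four sets of radii, all with ratio below $0.23$~\cite{three}. Both classifications use computer algebra. Kikianty and Messerschmidt~\cite{km} obtained a conditional finiteness theorem for the sets of radii in each dimension and for each number of sizes. The papers~\cite{three,km} ask whether there are compact packings that do not come from filling the holes of a classical packing. In particular, these results leave open whether many slightly different sizes could give a much more uniform compact packing of space. We show that they cannot.

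\subsection{Main results}
Put
\[
s=\sqrt2-1=0.41421\ldots,\qquad q_0=0.414.
\]
Take a close-packing (any stacking of hexagonal layers) in $\R^3$, the $D_4$ packing in $\R^4$, or the $E_8$ packing in $\R^8$, with balls of radius $1$. Its Delaunay cells are regular simplices or regular cross-polytopes of edge length $2$; see~\cite{cs}. Add a ball of radius $s$ at the center of each cross-polytope. Coning the cross-polytopes from their centers shows that the result is compact. We call these the \emph{reference packings}.

\begin{theorem}\label{thm:optimal}
Let $d\ge3$. Every compact packing of $\R^d$ satisfying \eqref{eq:bounded} has radius ratio at most $\sqrt2-1$. Equality holds if and only if $d\in\{3,4,8\}$ and the packing is similar to a reference packing.
\end{theorem}

The extremal value is isolated, with a gap independent of the dimension.

\begin{theorem}\label{thm:structure}
Let $d\ge3$, and let $\PP$ be a compact packing of $\R^d$ satisfying \eqref{eq:bounded}. If $q(\PP)\ge q_0$, then $d\in\{3,4,8\}$ and $\PP$ is similar to a reference packing.
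\end{theorem}

Thus the close-packings, $D_4$, and $E_8$ are singled out by a condition that mentions neither density nor lattices. For $d=3$, the inequality $q(\PP)\ge0.414$ reduces an arbitrary set of radii to the two-size case of~\cite{two}.

\subsection{Method of proof}
In the plane, a vertex imposes one angle equation for its one radius. For $d\ge3$ the equations belong to the faces of codimension two, and small clusters of balls are already rigid up to M\"obius transformations. We combine this rigidity with an extremal choice of ball.

We use the standard Lorentz coordinates for balls, as in~\cite{lmw}. In dimension three they attach an equilateral polygon to every edge. These polygons were used by Eppstein, Kuperberg, and Ziegler~\cite{ekz} for edge-tangent polytopes, and our Lemma~\ref{lem:cauchy} is a special case of the rigidity of convex ideal polyhedra~\cite{rivin}. The final step, which replaces the cells by regular ones and develops the resulting flat metric, follows the planar argument of Zhang~\cite[Section~6]{zhang}.

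Section~\ref{sec:definitions} collects the formulas. Section~\ref{sec:local} finds the link of a locally smallest ball for $3\le d\le9$. It is a cross-polytope, with the one exception of the icosahedron, which Section~\ref{sec:exceptional} removes. It follows that all balls whose links are not cross-polytopes have almost the same radius. Sections~\ref{sec:reference} and~\ref{sec:global} deduce the dimension, the triangulation, and the exact radii. Appendix~\ref{app:high} treats $d\ge10$ by a homological version of the local argument. All decimals below are roundings of explicit elementary expressions.

\section{Definitions and curvature formulas}\label{sec:definitions}
We identify a ball with its vertex and write $k_v=1/r_v$ for its \emph{curvature}. \emph{Neighbors} are balls joined by an edge of $\TT$, and $\Lk(F)$ is the link of a face $F$. A \emph{ridge} is a face with $d-1$ vertices. Its link is a cycle, whose length is the \emph{degree} of the ridge. A \emph{clique} is a set of pairwise tangent balls; it need not be a face.

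\subsection{Lorentz coordinates and angles}
Give $\R\times\R^d\times\R$ the form $\ip{(k,y,l)}{(k',y',l')}=y\cdot y'-(kl'+k'l)/2$, of signature $(d+1,1)$. Its linear isometries are the \emph{Lorentz maps}. Set
\[
b_v=(k_v,\;k_vx_v,\;k_v|x_v|^2-r_v),\qquad \omega=(0,0,-2).
\]
Then $\ip{b_v}{b_v}=1$, $\ip\omega\omega=0$, and $k_v=\ip{b_v}\omega$. Define
\[
e(u,v)=\frac{1-\ip{b_u}{b_v}}2=\frac{|x_u-x_v|^2-(r_u-r_v)^2}{4r_ur_v}.
\]
Distinct balls of a packing have $e\ge1$, with equality exactly when they are tangent.

For a clique $F$ of $f\ge2$ balls, put
\[
\sigma=\sum_{i\in F}k_i,\qquad \tau=\sum_{i\in F}k_i^2,\qquad D=\sigma^2-(f-2)\tau.
\]
Let $f\ge3$. The Gram matrix of the $b_i$ is $2I-J$, where $J$ is the all-ones matrix. It has signature $(f-1,1)$ and inverse $\frac12(I-J/(f-2))$. Hence the orthogonal complement of the $b_i$ is positive definite. The component $\omega^\perp$ of $\omega$ in it satisfies
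\begin{equation}\label{eq:perp}
\ip{\omega^\perp}{\omega^\perp}=\frac{D}{2(f-2)},\qquad
\ip{b_z}{\omega^\perp}=k_z-\frac{\sigma}{f-2}
\end{equation}
for every $z$ tangent to all of $F$. The centers of $F$ are affinely dependent exactly when $\omega$ lies in the span of the $b_i$, that is, when $D=0$. For $f=d+2$, the equation $D=0$ is the Soddy--Gosset relation.

Now let $f\ge2$, and suppose that the centers of $F$ are affinely independent. For $z$ tangent to all of $F$, let $p_z$ be $k_z/2$ times the component of $x_z-x_i$ normal to their affine hull, where $i\in F$. If $F$ is a face, the directions of the $p_z$, $z\in\Lk(F)$, realize $\Lk(F)$ as a triangulation of the unit normal sphere. For a ridge, the angles between consecutive $p_z$ are the dihedral angles.

\begin{lemma}\label{lem:projection}
For $z,z'$ tangent to all of $F$, possibly equal,
\begin{equation}\label{eq:projection}
2p_z\cdot p_{z'}=1-e(z,z')+H(k_z,k_{z'}),\qquad
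H(t,t')=\frac{\sigma(t+t')-\tau-(f-2)tt'}{D}.
\end{equation}
In particular, for $F=\{v,w\}$,
\begin{equation}\label{eq:edge}
|p_z-p_{z'}|^2=e(z,z'),\qquad
|p_z|^2=\frac{k_z}{\sigma}+\frac{k_vk_w}{\sigma^2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $W$ be the span of $\omega$ and the $b_i$. Its orthogonal complement consists of the vectors $(0,n,2n\cdot x_i)$ with $n$ normal to the affine hull. The projection of $b_z$ to it has $n=2p_z$. The projection of $b_z$ to $W$ is
\[
\frac1D\Bigl(\sum_{i\in F}\bigl(\sigma k_z-\tau-\nu k_i\bigr)b_i+2\nu\omega\Bigr),
\qquad \nu=(f-2)k_z-\sigma,
\]
since this vector has product $-1$ with each $b_i$ and product $k_z$ with $\omega$. Its product with $b_{z'}$ is $-1-2H(k_z,k_{z'})$. Subtracting this from $\ip{b_z}{b_{z'}}=1-2e(z,z')$ gives \eqref{eq:projection}.
\end{proof}

These identities are linear algebra. They remain valid for unit Lorentz vectors that have the stated products but are not balls of $\PP$.

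\begin{lemma}\label{lem:angle}
Let $F$ be a clique of $f\ge3$ balls, and let $z\ne z'$ be balls of $\PP$ tangent to all of $F$. Suppose that $k_z,k_{z'}\le k_i$ for all but at most one $i\in F$. Then $p_z,p_{z'}$ are defined and nonzero, and their angle $\gamma$ satisfies $\cos\gamma<1/f$.
\end{lemma}
\begin{proof}
Write $\sigma=\sigma'+t$, where $t$ is the possibly exceptional curvature. Then $k_z\le\sigma'/(f-1)$, so $\omega^\perp\ne0$ and $D>0$ by \eqref{eq:perp}. Since $\tau\ge\sigma'^2/(f-1)+t^2$,
\[
(f-1)\bigl(\sigma-(f-2)k_z\bigr)^2\ge\frac{\sigma'^2}{f-1}+2\sigma't+(f-1)t^2>D.
\]
Put $c=1/(f-1)$ and $x=(\sigma-(f-2)k_z)/\sqrt{(f-1)D}$, and define $x'$ likewise. We have shown that $x,x'>c$. With $C=2(f-2)/(f-1)$, formula \eqref{eq:projection} gives
\[
C|p_z|^2=1-x^2,\qquad C|p_{z'}|^2=1-x'^2,\qquad C\,p_z\cdot p_{z'}\le c-xx'.
\]
If $p_z=0$, then $x=1$ and $x'\le c$, which is false; similarly $p_{z'}\ne0$. We may assume that $P=xx'<c$ and $\cos\gamma>0$. The inequality $(x-c)(x'-c)>0$ gives $x+x'<c+P/c$. Therefore
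\[
(1-x^2)(1-x'^2)=(1+P)^2-(x+x')^2>(1-c^2)(1-P^2/c^2).
\]
As $P>c^2$, we obtain
\[
\cos^2\gamma<\frac{c^2}{1-c^2}\cdot\frac{c-P}{c+P}<\frac{c^2}{(1+c)^2}=\frac1{f^2}.\qedhere
\]
\end{proof}

\subsection{Cross-polytopes}
\begin{lemma}\label{lem:cross}
Let $j\ge3$. Consider a clique $F$ of $d+1-j$ balls and $j$ disjoint pairs of further balls of $\PP$. Suppose that any two of these balls that do not form a pair are tangent. Then there are a vector $m$ with $\ip mm=-1$ and an orthonormal basis $(n_i)$ of $m^\perp$, indexed by $F$ and by the pairs, such that the balls of $F$ are $m+\sqrt2n_i$ and the pairs are $m\pm\sqrt2n_i$.

In particular, each pair has $e=2$, and the curvatures are $\mu(1\pm\sqrt2\xi_i)$, where $\mu>0$ and $\sum\xi_i^2=1$.
\end{lemma}
\begin{proof}
The $j$ differences of paired vectors have positive norm. They are orthogonal to one another, to the midpoints $m_i$ of all pairs, and to the balls of $F$. So the $d+1$ vectors consisting of $F$ and the $m_i$ satisfy at least $j-1\ge2$ independent relations. Their Gram matrix is $\operatorname{diag}(y_i)-J$, with $y_i=2$ on $F$ and $y_i=2-e$ for a pair. Such a matrix has nullity at most one if no $y_i$ vanishes, and nullity $n-1$ if $n\ge1$ of them vanish. Thus $e=2$ for every pair. Then $\ip{m_i}{m_l}=-1$ for all $i,l$, which forces the $m_i$ to be one vector $m$. Direct calculation shows that the vectors $(b-m)/\sqrt2$ give the required basis. Finally, put $\mu=\ip m\omega$ and $\mu\xi_i=\ip{n_i}\omega$, and use $\ip\omega\omega=0$.
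\end{proof}

In this situation, fix $w\in F$ and put $G=F\setminus\{w\}$. For $\eps\in\{\pm1\}^j$, let $\Phi_\eps$ be the clique of $d$ balls consisting of $G$ and the paired balls $m+\sqrt2\eps_in_i$. The next lemma produces a partner for $w$.

\begin{lemma}[Extension]\label{lem:extension}
Suppose that for each $\eps$ a ball $z_\eps\ne w$ of $\PP$ is tangent to all of $\Phi_\eps$. Assume one of the following:
\begin{enumerate}
\item $d\ge10$;
\item $5\le d\le9$, the set $G$ is nonempty, all its curvatures are at least $k_w$, and the paired balls and the $z_\eps$ have curvature at most $k_w$.
\end{enumerate}
Then some $z_\eps$ is the ball $m-\sqrt2n_w$, which is tangent to all the paired balls.
\end{lemma}
\begin{proof}
Tangency to $\Phi_\eps$ and the unit norm give
\[
b_{z_\eps}=(2\eta+1)m+\sqrt2\,\eta\Bigl(\sum_{i\in G}n_i+\sum_{i=1}^j\eps_in_i\Bigr)+\sqrt2\,\zeta n_w,
\qquad (d-2)\eta^2-2\eta+\zeta^2=1,
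\]
where $\eta,\zeta$ depend on $\eps$. The ball $z_\eps$ is not a paired ball. Disjointness from the paired balls gives $\eta\ge0$, and disjointness from $w$ gives $\zeta\le\eta$. If $\eta=0$, then $\zeta=-1$ and we are done.

Suppose that $\eta>0$ for every $\eps$. The $z_\eps$ are then distinct. Put $x=1/\eta$, $g=-\zeta/\eta\ge-1$, and $t=x+1+g$. The norm equation becomes $(x+1)^2-g^2=d-1$. Hence $t>0$, and $g=\frac12(t-(d-1)/t)$ increases with $t$. Let two sign vectors differ in $h\ge1$ places, and mark the data of the second with primes. Disjointness says that
\begin{align}
E_h:=\frac{\ip{b_z}{b_{z'}}+1}{2\eta\eta'}
&=d-2-2h-x-x'+gg'\label{eq:E1}\\
&=d-1-2h-(d-1)\Bigl(\frac1t+\frac1{t'}\Bigr)+(g-1)(g'-1)\label{eq:E2}
\end{align}
is at most zero.

(i) Here $d-3-2\sqrt d>0$. If $g,g'\le1$, then $x,x'\le\sqrt d-1$, and \eqref{eq:E1} gives $E_1\ge d-3-2\sqrt d$. If $g,g'\ge1$, then $t,t'\ge\sqrt d+1$, and \eqref{eq:E2} gives $E_h\ge d-3-2\sqrt d$ for $h\le2$. Vary only the first two signs. At most one of the four resulting balls has $g\ge1$. Two of the others differ in one sign, which is a contradiction.

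(ii) The hypotheses give $\xi_i\ge\xi_w\ge0$ for $i\in G$, so $2\xi_w\le\sqrt2$. Orient and order the pairs so that $0\le\xi_1\le\dots\le\xi_j$, and take $\eps=(\pm1,1,\dots,1)$. For both choices,
\[
X:=\sum_{i\in G}\xi_i+\sum_{i=1}^j\eps_i\xi_i\ge\xi_w.
\]
The inequality $k_{z_\eps}\le k_w$ reads $\eta(\sqrt2+X)\le(1-\zeta)\xi_w$. It follows that $\xi_w>0$ and $1-\zeta\ge3\eta$, that is, $t\ge4$. Then $g,g'\ge(17-d)/8\ge1$, and \eqref{eq:E2} gives the contradiction
\[
E_1\ge\frac{d-5}2+\Bigl(\frac{9-d}8\Bigr)^2>0.\qedhere
\]
\end{proof}

\section{Local restrictions}\label{sec:local}
From here until the proofs of the main theorems, we assume
\begin{equation}\label{eq:standing}
3\le d\le9,\qquad q_0\le k_v\le1\quad\text{for all }v.
\end{equation}

\subsection{Cliques and small balls}
For $n$ numbers $k_i\in[q_0,1]$, summing $(k_i-q_0)(1-k_i)\ge0$ gives $(1+q_0)\sigma\ge\tau+nq_0\ge2\sqrt{nq_0\tau}$. Thus
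\begin{equation}\label{eq:kantorovich}
\sigma^2\ge0.828\,n\tau>(n-2)\tau\qquad(n\le11).
\end{equation}

\begin{lemma}\label{lem:clique}
Every ridge has degree at least four. A ball tangent to all $d$ balls of a $(d-1)$-face belongs to the link of that face.
\end{lemma}
\begin{proof}
By \eqref{eq:kantorovich} and the Soddy--Gosset relation, no $d+2$ unit vectors with mutual products $-1$ have all their curvatures in $[q_0,1]$. This excludes degree three.

The unit vectors having product $-1$ with the $d$ balls of a face form a circle. Its plane is spanned by $\omega^\perp$ and the normal direction of the face. So it has an angular parameter $\psi\in[-\pi,\pi]$ such that the curvature is monotone in $|\psi|$, and the two vertices of the link have parameters of opposite signs. A third ball would share a closed half-circle with one of them. These two vectors have product at most $-1$. Moving one toward the other until the product is $-1$ keeps its curvature in $[q_0,1]$ and gives a forbidden set of $d+2$ vectors.
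\end{proof}

Call a ball \emph{small} if its link is combinatorially the boundary of a cross-polytope, and \emph{large} otherwise. For now these words describe only the link. Put $q_1=0.4145$.

\begin{lemma}\label{lem:small}
A small ball has curvature greater than $q_1$, and its neighbors have curvature less than $q_1$. In particular, its neighbors are large.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:cross}, the ball has curvature $\mu+\delta_0$ and its neighbors have curvatures $\mu\pm\delta_i$, $1\le i\le d$, where $\sum_{i=0}^d\delta_i^2=2\mu^2$. For $i\ge1$ we have $|\delta_i|\le\mu(1-q_0)/(1+q_0)<0.415\mu$. Hence $|\delta_0|>0.67\mu$. By \eqref{eq:standing}, this forces $\delta_0>0$ and $\mu<0.6$, and it proves the first assertion. Also $|\delta_i|\le\mu-q_0$, so
\[
(1-\mu)^2+9(\mu-q_0)^2-2\mu^2\ge0.
\]
The left side is convex in $\mu$ and negative at $0.41425$ and at $0.6$. Therefore $\mu<0.41425$ and $\mu+|\delta_i|\le2\mu-q_0<q_1$.
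\end{proof}

Let $\alpha_d=\arccos(1/d)$ and $\beta_d=\arccos((2-d)/d)$ be the dihedral angles of the regular simplex and cross-polytope.

\begin{lemma}\label{lem:near}
Let $F$ be a ridge. A $d$-simplex containing $F$ with all curvatures in $[q_0,q_1]$ has dihedral angle within $0.2\dg$ of $\alpha_d$ at $F$. If $y\in\Lk(F)$ is small, the two simplices containing $F\cup\{y\}$ have total angle within $0.2\dg$ of $\beta_d$ at $F$.
\end{lemma}
\begin{proof}
Let $z,z'$ be the other vertices of the simplex, or the two vertices next to $y$ in $\Lk(F)$. Then $e(z,z')$ is $1$ or $2$, respectively, and $F,z,z'$ have curvatures in $[q_0,q_1]$. Rescale so that the mean curvature of $F$ is $1$. These curvatures now lie within $0.00121$ of $1$. With $f=d-1$ and $U=\sum_{i\in F}(k_i-1)^2$,
\[
fH(1+\delta,1+\delta')=\frac{1+\delta+\delta'-\frac12\bigl(U+(f-2)\delta\delta'\bigr)}{1-(f-2)U/(2f)}.
\]
For the curvatures of $z,z'$, this is within $0.0025$ of $1$. By \eqref{eq:projection}, the cosine of the angle between $p_z$ and $p_{z'}$ is within $0.005/d$ of $\cos\alpha_d$ or $\cos\beta_d$. Both $\sin\alpha_d$ and $\sin\beta_d$ exceed $2.8/d$, so the angular error is below $0.2\dg$. The same formula gives $H(k_y,k_z),H(k_y,k_{z'})>0$. Thus the two angles next to $p_y$ are acute, and their sum is the angle between $p_z$ and $p_{z'}$.
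\end{proof}

\subsection{Flowers in dimension three}\label{subsec:flowers}
Let $d=3$. A \emph{flower} consists of a ball $v$ and of balls tangent to it, indexed by the vertices of a triangulated sphere, such that adjacent balls are tangent and the tetrahedra of centers triangulate a neighborhood of $x_v$. Every ball of $\PP$ has a flower.

By \eqref{eq:edge}, the points $p_z$ of an edge $vw$ form a plane polygon with unit sides that winds once around the origin. If $p_y,p_z$ are consecutive, the angle $\psi$ at $p_y$ in the triangle $0p_yp_z$ satisfies
\begin{equation}\label{eq:psi}
\cos\psi=\frac{k_v+k_w+k_y-k_z}{2\sqrt{k_vk_w+k_wk_y+k_yk_v}}.
\end{equation}
Under \eqref{eq:standing}, this lies in $(0,3/4)$. For the upper bound, the denominator is concave, so it suffices to check the vertices of the cube of curvatures. Hence the polygons of $\PP$ are strictly convex, and their angles exceed $82\dg$.

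If $p_z,p_y,p_{z'}$ are consecutive, the polygon angle $\theta$ at $p_y$ satisfies $e(z,z')=2-2\cos\theta$. It therefore depends only on the triangle $vwy$, and we call it the \emph{angle of that triangle}. Call a flower \emph{convex} if the polygons of all edges at its center are strictly convex.

\begin{lemma}\label{lem:cauchy}
Two convex flowers with isomorphic links have congruent corresponding polygons, and a Lorentz map carries one flower to the other.
\end{lemma}
\begin{proof}
We use the two lemmas in Cauchy's rigidity theorem~\cite{az}. First, for two convex polygons with equal corresponding sides, the differences of the angles either all vanish or change sign at least four times. Second, if a nonempty set of edges of a simple plane graph carries signs, then some vertex meeting this set has at most two sign changes. Give an edge $wy$ of the link the sign of the difference of the two angles of $vwy$. The two lemmas show that all differences vanish.

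By \eqref{eq:edge}, the balls in the star of an edge $vw$ now have the same Gram matrix in both flowers. The five balls of two adjacent tetrahedra have Gram determinant $16e(e-4)\ne0$, where $e=2-2\cos\theta$, so they form a basis. Each edge at $v$ thus determines a Lorentz map. Two edges of one triangle share such a basis, so all these maps agree.
\end{proof}

\subsection{The link of a locally smallest ball}
\begin{proposition}\label{prop:local}
If $k_v\ge k_z$ for every neighbor $z$ of $v$, then either $v$ is small, or $d=3$ and $\Lk(v)$ is an icosahedron.
\end{proposition}

We use the classical list of triangulated spheres with all degrees four or five. They are the octahedron, pentagonal bipyramid, snub disphenoid, triaugmented triangular prism, gyroelongated square bipyramid, and icosahedron. We denote them by $K_6,K_7,K_8,K_9,K_{10},K_{12}$, according to the number of vertices. Each has a unique convex realization with unit edges. By Freudenthal and van der Waerden~\cite{fw}, these are the only strictly convex polyhedra with unit equilateral faces and no vertex of degree three.

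\begin{proof}[Proof for $5\le d\le9$]
Put $F_1=\{v\}$, and obtain $F_{f+1}$ from $F_f$ by adding a vertex of greatest curvature in $\Lk(F_f)$. Every curvature in $\Lk(F_f)$ is then at most every curvature in $F_f$. We show by descending induction that $\Lk(F_f)$ is a cross-polytope for $1\le f\le d-2$.

For $u\in\Lk(F_{d-2})$, Lemma~\ref{lem:angle} applies to the ridge $F_{d-2}\cup\{u\}$. Its dihedral angles have cosine less than $1/4$, so they exceed $72\dg$. By Lemma~\ref{lem:clique}, its degree is four. Hence $\Lk(F_{d-2})$ is an octahedron.

Let $F_{f+1}=F_f\cup\{w\}$, and suppose that its link $C$ is a cross-polytope with at least three pairs. Let $z_\eps$ be the vertex opposite $w$ across the face $\Phi_\eps$. Lemma~\ref{lem:extension}(ii), with $G=F_f$, gives a ball $w'\ne w$ tangent to all of $F_f$ and $C$. By Lemma~\ref{lem:clique}, every $z_\eps$ equals $w'$. The sphere $\Lk(F_f)$ therefore contains the suspension of $C$ with poles $w,w'$, and so equals it.
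\end{proof}

\begin{proof}[Proof for $d=4$]
Let $w$ be any neighbor of $v$. By \eqref{eq:edge}, the points $p_z$, $z\in\Lk(vw)$, span a surface in $\R^3$ with unit equilateral faces, star-shaped about the origin. All curvatures involved lie in $[q_0k_v,k_v]$, so
\begin{equation}\label{eq:four}
|p_z|^2\le1-\frac{k_w^2}{\sigma^2}<0.92,\qquad
|p_z|^2-|p_y|^2\le\frac{1-q_0}{1+q_0}<0.42.
\end{equation}
Let $p_1p_2p_z$ be a face and $o$ the midpoint of $p_1p_2$. Then
\[
-2\,o\cdot(p_z-o)=\tfrac12\bigl(|p_1|^2+|p_2|^2\bigr)+\tfrac12-|p_z|^2>0.
\]
So the plane through $0,p_1,p_2$ divides the interior dihedral angle at $p_1p_2$ into two acute angles. The surface is thus strictly convex. By Lemma~\ref{lem:clique}, it is one of the six polyhedra above.

The squared distances $\rho^2$ of their vertices from their centers are as follows.
\[
\begin{array}{c|cccccc}
&K_6&K_7&K_8&K_9&K_{10}&K_{12}\\\hline
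\text{degree }4&0.500&0.724&0.865&0.992&1.271&\\
\text{degree }5&&0.276&0.458&0.583&0.677&0.905
\end{array}
\]
The vertices of each degree have their centroid at the center $O$. The mean of $|p_z|^2$ over them is therefore $|O|^2+\rho^2$. Now \eqref{eq:four} excludes $K_7,K_9,K_{10}$. If $w$ has the greatest curvature among the neighbors of $v$, then $|p_z|^2\le1-k_v^2/\sigma^2\le3/4$. This also excludes $K_8$ and $K_{12}$, so $\Lk(vw)$ is a regular octahedron.

Suppose that $\Lk(vw)$ is an octahedron and $u\in\Lk(vw)$. The link of $vwu$ is a four-cycle with $e=2$ on both diagonals. Thus $w$ has degree four in the polyhedron of $vu$, and its opposite neighbors are at distance $\sqrt2$. In $K_8$ one of these distances is $1.289\ldots$, so $\Lk(vu)$ is again an octahedron. By connectedness, all ridges containing $v$ have degree four. The eight vertices of $\Lk(v)$ opposite $w$ across the faces of $\Lk(vw)$ therefore coincide, and $\Lk(v)$ is a cross-polytope.
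\end{proof}

\begin{proof}[Proof for $d=3$]
For an edge $vw$, formula \eqref{eq:edge} gives $|p_z|<1$. Each side of the polygon subtends more than $60\dg$ at the origin. Hence $\Lk(v)$ has only degrees four and five. We exclude $K_7,\dots,K_{10}$ by comparison with symmetric flowers.

Take a central ball of curvature $1$, and balls of curvatures $a_z-1$ touching it in unit directions $u_z$. Two of the latter are tangent exactly when
\begin{equation}\label{eq:model}
a_za_{z'}(1-u_z\cdot u_{z'})=2.
\end{equation}
Here are solutions in which $a_z$ takes one value $a_4$ at degree four and one value $a_5$ at degree five.
\[
\begin{array}{c|l|cc}
&\text{directions}&a_4&a_5\\\hline
K_7&\text{regular equatorial pentagon, two poles}&1.701&1.176\\
K_8&\text{given below}&1.95&1.36\\
K_9&\text{uniform triangular prism, normals of its squares}&2.105&1.528\\
K_{10}&\text{uniform square antiprism, two poles}&2.486&1.645
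\end{array}
\]
For $K_7$, $a_4=1/\sin36\dg$ and $a_5=2/a_4$. For $K_9$ and $K_{10}$, $a_5$ is the circumdiameter of the prism or antiprism with unit edges, and \eqref{eq:model} determines $a_4$.

For $K_8$, take the directions $(\pm\sin\beta,0,\cos\beta)$ and $(0,\pm\sin\beta,-\cos\beta)$ at degree four, and $(0,\pm\sin\alpha,\cos\alpha)$ and $(\pm\sin\alpha,0,-\cos\alpha)$ at degree five. Set
\[
\tan^2\beta=X,\qquad\tan^2\alpha=\frac4X,\qquad a_4^2=\frac{X+1}X,\qquad a_5^2=\frac{X+4}{X+2},
\]
with $\alpha,\beta$ acute. The equations \eqref{eq:model} reduce to $\sqrt{(X+1)(X+4)/X}=1+2\sqrt{X+2}$. A sign change gives a root in $(0.35,0.36)$, and there $a_4/a_5>1.42$.

In all four cases $a_5<a_4<2a_5$, so these flowers are convex by \eqref{eq:psi}. Suppose that $\Lk(v)$ is one of the four types. By Lemma~\ref{lem:cauchy}, the flower of $v$ is a Lorentz image of the model. In the model centered at the origin, $b_z+b_v=a_z(1,u_z,1)\in b_v^\perp$. In $\PP$, the vector $\omega/k_v-b_v$ lies in $b_v^\perp$, has norm $-1$, and has product $1+k_z/k_v$ with $b_z+b_v$. Consequently
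\[
1+k_z/k_v=a_z\bigl(\sqrt{1+|t|^2}+t\cdot u_z\bigr)
\]
for some $t\in\R^3$. The left side lies in $[1.414,2]$, and the $u_z$ of each degree sum to zero. Averaging gives $a_4\le2$ and $a_4/a_5<1.415$. The first inequality excludes $K_9,K_{10}$, and the second excludes $K_7,K_8$.
\end{proof}

\section{Excluding the exceptional flower}\label{sec:exceptional}
An icosahedral flower can have radius ratio $0.90$, so it cannot be excluded by its own radii. The obstruction appears five layers away.

\begin{theorem}\label{thm:large}
Under \eqref{eq:standing}, every large ball has curvature at most $q_1$.
\end{theorem}

Suppose that the supremum $\kappa$ of the curvatures of large balls exceeds $q_1$. We may assume that it is attained. Indeed, translate large balls with curvatures tending to $\kappa$ to the origin. The centers are uniformly separated, the edges are bounded, and the simplices are uniformly nondegenerate by \eqref{eq:kantorovich} with $n=d+1$. Along a subsequence, the combinatorics of every bounded patch stabilizes and its balls converge. The limit is a compact packing satisfying \eqref{eq:standing}, in which $\kappa$ is the maximum curvature of a large ball.

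Let $v$ be large with $k_v=\kappa$. By Lemma~\ref{lem:small}, all its neighbors are large, so their curvatures are at most $\kappa$. Proposition~\ref{prop:local} shows that $d=3$ and that $\Lk(v)$ is an icosahedron. The rest of this section excludes that case.

\subsection{Comparison with the 600-cell}
Let $Y\subset S^3$ be the vertex set of the regular $600$-cell, with edges of spherical length $36\dg$; see~\cite{coxeter}. Fix $y_0\in Y$ and put $c=\cos18\dg$. In Lorentz space with the first coordinate timelike, the vectors $b_y=(c,y)/\sin18\dg$ have norm $1$, and adjacent ones have product $-1$. Stereographic projection from $-y_0$ turns $y_0$ and its neighbors into the regular icosahedral flower. By Lemma~\ref{lem:cauchy}, we may identify these thirteen vectors with the flower of $v$.

Since $\omega$ is null and these thirteen curvatures are positive,
\[
\ip{b_y}\omega=\lambda(c+\xi\cdot y)\qquad(y\in Y)
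\]
for some $\lambda>0$ and $\xi\in S^3$. The function $\xi\cdot y$ has a local, hence global, maximum on the polytope at $y_0$. The inradius of the $600$-cell is $0.9256\ldots$, so
\begin{equation}\label{eq:xi}
\angle(\xi,y_0)<22.3\dg,\qquad1.87\lambda<\kappa<1.952\lambda.
\end{equation}

Call a face of the $600$-cell \emph{present} if its vectors $b_y$ are balls of $\PP$ that form a face of $\TT$. Call an edge \emph{complete} if its five tetrahedra are present. A present vertex has curvature at least $q_0\ge q_0\kappa$, so
\begin{equation}\label{eq:present}
\xi\cdot y>-0.18\qquad\text{for every present }y.
\end{equation}

A present edge with spherical midpoint $n$ has $\sigma=2c\lambda(1+\xi\cdot n)$. By \eqref{eq:edge} and Lemma~\ref{lem:small}, its polygon satisfies
\begin{align}
|p_z|^2&\le\kappa/\sigma+1/4&&\text{if $z$ is large},\label{eq:upper}\\
|p_z|^2&>0.749&&\text{for all $z$, if the link contains a small ball}.\label{eq:lower}
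\end{align}
We shall also use the following consequence of the cosine rule. If a triangle has sides $\rho,\rho',\ell$ with $|\rho^2-\rho'^2|<\ell^2$, then the angle opposite $\ell$ decreases as $\rho$ or $\rho'$ increases.

\subsection{Completing the edges}
\begin{lemma}\label{lem:first}
Every edge joining two neighbors of $y_0$ is complete.
\end{lemma}
\begin{proof}
The midpoint is less than $31.8\dg$ from $y_0$. Hence $\xi\cdot n>0.58$ and $\sigma>1.53\kappa$. Large balls in the link have $|p_z|^2<0.904$, so a side joining two of them subtends more than $63\dg$ at the origin. The two sides at $p_{y_0}$ are of this kind. They meet at $108\dg$, and their other endpoints are $1.618\ldots$ apart.

Suppose that the link contains a small ball. By \eqref{eq:lower}, a side between large balls then subtends less than $71\dg$, and the two sides at $p_{y_0}$ together subtend less than $139\dg$. By Lemma~\ref{lem:near}, each small ball accounts for an angle between $109.2\dg$ and $109.7\dg$. One small ball leaves an angle between $250.3\dg$ and $250.8\dg$, which is too much for three sides and too little for four. Two small balls leave an angle between $140.6\dg$ and $141.6\dg$, which is too much for the two sides at $p_{y_0}$ and too little for three sides. Three small balls leave no room for those two sides. Hence the link has no small ball.

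The polygon therefore has at most five sides. It is not a rhombus, since that would have an angle of $72\dg$. So it is a convex equilateral pentagon with angle $108\dg$ at $p_{y_0}$. By Cauchy's first lemma, its other four angles differ from $108\dg$ with alternating signs, unless it is regular. In particular, the two angles next to $p_{y_0}$ deviate with opposite signs. These are the angles of the two triangles of $\Lk(v)$ at the given edge.

Label every face of the icosahedron $\Lk(v)$ by the sign of its deviation. Adjacent faces have opposite labels or both have label zero. Five faces surround a vertex, so all labels vanish. Every pentagon is thus regular. By \eqref{eq:edge}, its balls have the same products as the corresponding $b_y$ with the basis given by the two known tetrahedra. They are therefore those vectors.
\end{proof}

\begin{lemma}\label{lem:closing}
Suppose that three consecutive tetrahedra at an edge are present and that $\xi\cdot n\ge0.03$. Then the edge is complete.
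\end{lemma}
\begin{proof}
Here $\sigma>\kappa$ by \eqref{eq:xi}. The five vectors $b_y$ around the edge project to a regular unit pentagon. Let $O$ be its center and $R=0.8506\ldots$ its circumradius. Four consecutive vertices $P_1,\dots,P_4$ belong to the actual polygon.

By \eqref{eq:edge}, the curvature varies sinusoidally around the regular pentagon, with amplitude $2\sigma R|O|$. The five points $y$ lie on a circle of radius $2R\sin18\dg$, so this amplitude is at most $2\lambda R\sin18\dg$. Hence
\[
|O|\le\lambda\sin18\dg/\sigma<0.166.
\]
Some $P_i-O$ makes an angle of at most $72\dg$ with $-O$, unless $O=0$. For this vertex,
\[
|P_i|^2\le R^2+|O|^2-2R|O|\cos72\dg\le R^2<0.749.
\]
By \eqref{eq:lower}, the link has no small ball. By \eqref{eq:upper}, every vertex of the actual polygon is within $\sqrt5/2+0.166<1.29$ of $O$.

The actual polygon is convex and contains $O$. Its remaining path from $P_4$ to $P_1$ subtends $144\dg$ at $O$. An intermediate vertex of this path is at distance at least $1$ from both $P_1$ and $P_4$. Seen from $O$, it is within $72\dg$ of one of them, so its distance from $O$ is at least $R$. The first and last sides of the path therefore each subtend at least
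\[
\arccos\frac{R^2+1.29^2-1}{2R\cdot1.29}>50\dg,
\]
and any other side subtends at least $2\arcsin(0.5/1.29)>45\dg$. So the path has only two sides, and convexity makes the polygon the regular pentagon. Its fifth ball is identified as in Lemma~\ref{lem:first}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Let layers $0,\dots,5$ of $Y$ be the vertices at distances $0\dg$, $36\dg$, $60\dg$, $72\dg$, $90\dg$, and $108\dg$ from $y_0$. Layers $1,3,5$ lie in the directions of the vertices of an icosahedron, layer $2$ in the directions of its faces, and layer $4$ in the directions of its edges. Name a face by the layers of its vertices. By Lemma~\ref{lem:first}, all tetrahedra of types $1112$ and $1122$ are present. The next incidences are as follows.
\[
\begin{array}{c|c|l|c}
\text{edge}&\text{link}&\text{three consecutive tetrahedra}&\text{new type}\\\hline
12&2,1,1,2,3&1122,\ 1112,\ 1122&1223\\
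22&3,1,1,3,4&1223,\ 1122,\ 1223&2234\\
23&2,1,2,4,4&1223,\ 1223,\ 2234&2344\\
34&4,2,2,4,5&2344,\ 2234,\ 2344&3445
\end{array}
\]
The edges in the first three rows have midpoints within $65\dg$ of $y_0$. By \eqref{eq:xi}, they satisfy $\xi\cdot n>\cos87.3\dg>0.03$. Lemma~\ref{lem:closing} completes them in the order listed. In particular, all of layer $4$ is present.

This layer is an icosidodecahedron in $y_0^\perp$ with inradius greater than $0.85$. By \eqref{eq:present}, the component $\xi'$ of $\xi$ in $y_0^\perp$ has length less than $0.212$, and so $\xi\cdot y_0>0.977$. The mean of $(\xi\cdot u)^2$ over the twelve icosahedral unit directions $u\in y_0^\perp$ is $|\xi'|^2/3$. Choose one with $0\le\xi\cdot u<0.123$, and put
\[
y_\pm=\pm\cos72\dg\,y_0+\sin72\dg\,u.
\]
The vertex $y_+$ lies in layer $3$. Its five neighbors in layer $4$ sum to a positive multiple of $u$, so one of them, $y$, has $\xi\cdot y\ge0$. The edge $y_+y$ has $\xi\cdot n>0.15$. It is complete by Lemma~\ref{lem:closing} and the last row of the table. Thus $y_-$ is present. But
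\[
\xi\cdot y_-<-0.309\cdot0.977+0.952\cdot0.123<-0.18,
\]
contrary to \eqref{eq:present}.
\end{proof}

\section{The reference radius assignment}\label{sec:reference}
No two small balls are neighbors. We can therefore group the simplices of $\TT$ into \emph{cells} of two kinds: single simplices with only large vertices, and stars of small balls. The latter are combinatorial cross-polytopes. Call a ridge \emph{large} if all its vertices are large.

\begin{lemma}\label{lem:dimension}
If a large ridge lies in $a$ simplicial cells and $b$ cross-polytopal cells, then
\[
(d;a,b)\in\{(3;2,2),\ (4;0,3),\ (8;1,2)\}.
\]
In each of these cases $a\alpha_d+b\beta_d=2\pi$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:large} and Lemma~\ref{lem:near}, we have $a+b\le5$, and $a\alpha_d+b\beta_d$ is within $1\dg$ of $360\dg$. The angles, in degrees, are
\[
\begin{array}{c|ccccccc}
d&3&4&5&6&7&8&9\\\hline
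\alpha_d&70.53&75.52&78.46&80.41&81.79&82.82&83.62\\
\beta_d&109.47&120&126.87&131.81&135.58&138.59&141.06
\end{array}
\]
Every combination other than the three stated ones misses $360\dg$ by more than $2\dg$; the closest is $3\alpha_5+\beta_5=362.26\dg$. The exact equalities follow from $\alpha_3+\beta_3=\pi$, $\beta_4=2\pi/3$, and $\cos2\beta_8=1/8$.
\end{proof}

Large ridges exist, so $d\in\{3,4,8\}$. Assign the \emph{reference radius} $s$ to every small ball and $1$ to every large ball.

\begin{proposition}\label{prop:reference}
These radii are realized by a reference packing $\PP^*$ whose triangulation is isomorphic to $\TT$.
\end{proposition}
\begin{proof}
Give each simplex the Euclidean metric whose edge lengths are the sums of the reference radii. The cells become regular simplices and regular cross-polytopes. The total angle is $2\pi$ at a ridge containing a small ball, and also at a large ridge by Lemma~\ref{lem:dimension}.

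This metric is locally Euclidean. Indeed, by induction on the codimension, the link of a face of codimension at least three is a simply connected closed spherical manifold, and hence a round sphere. The metric is complete because there are only two shapes of simplex. The space is simply connected, so it is isometric to $\R^d$.

Place balls with the reference radii at the vertices. The heights of the simplices are $\sqrt{2/d}>s$ at a small vertex and at least $\sqrt2$ at a large one. So each ball lies in the open star of its center. The balls therefore form a packing $\PP^*$ whose tangencies are exactly the edges of $\TT$.

For $d=3$, this is a compact packing with two sizes, and Fernique's theorem quoted in the introduction identifies it. For $d=4$, all cells are cross-polytopes, so one cell determines the whole tiling. For $d=8$, each large ridge lies in one simplex and two cross-polytopes. Thus a simplex is adjacent only to cross-polytopes, and the cells across two adjacent facets of a cross-polytope are of different kinds. One simplex therefore determines the tiling. The Delaunay tilings of $D_4$ and $E_8$ obey the same rules, by the table of angles, so they are these tilings.
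\end{proof}

\section{Comparison and identification in the whole space}\label{sec:global}
It remains to show that the actual radii are proportional to the reference radii. We mark the data of $\PP^*$ with a star.

\begin{lemma}\label{lem:global}
There is a Lorentz map $\Lambda$ with $b_u=\Lambda b_u^*$ for every large ball $u$.
\end{lemma}
\begin{proof}
Let $F$ be a large ridge. The large balls in $F\cup\Lk(F)$ have the same Gram matrix in $\PP$ and $\PP^*$. For $d=3$, this follows from Lemma~\ref{lem:cauchy}, since the flowers of both packings are convex. For $d=4,8$, the link contains only three large balls. Any two of them lie in a common cell, so their value of $e$ is $1$ or $2$ according to the kind of that cell.

Let $V_F$ be the set of large vertices of all cells containing $F$. By Lemma~\ref{lem:cross}, all opposite pairs in a cross-polytope have the same sum. Thus the vectors of $V_F$ are linear combinations of those just considered, with the same coefficients in both packings. The Gram matrices of $V_F$ therefore agree as well.

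In $\PP^*$, the vertices of two adjacent cells lie on no common sphere or hyperplane, because each cell has its circumcenter in its interior. Their vectors $(1,x_u^*,|x_u^*|^2-1)$ therefore span the Lorentz space. So there is a unique Lorentz map $\Lambda_F$ that matches $V_F$, and two ridges in a common facet of a cell give the same map. Any two large ridges are joined by a chain of such steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Proposition~\ref{prop:high} below excludes $d\ge10$. For $d\le9$, scale so that \eqref{eq:standing} holds. Lemma~\ref{lem:dimension} gives $d\in\{3,4,8\}$. By Lemma~\ref{lem:global}, every large ball satisfies
\[
k_u=\ip{b_u^*}{\Lambda^{-1}\omega}=A+B\cdot x_u^*+C|x_u^*|^2
\]
with constants $A,C\in\R$ and $B\in\R^d$. Every point of $\R^d$ is within bounded distance of some $x_u^*$, and the curvatures are bounded. Hence $B=0$ and $C=0$. All large balls have curvature $A$, and Lemma~\ref{lem:cross} gives curvature $(1+\sqrt2)A$ to all small balls.

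The simplicial homeomorphism from the triangulation of $\PP^*$ to that of $\PP$ now multiplies all edge lengths by $1/A$. It is therefore a similarity of $\R^d$, and it carries $\PP^*$ to $\PP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
The reference packings have ratio $s$. By Theorem~\ref{thm:structure}, every compact packing not similar to one of them has ratio less than $q_0<s$.
\end{proof}

\section{Further questions}
Theorem~\ref{thm:optimal} gives the exact optimum in dimensions $3$, $4$, and $8$. In dimensions $5$, $6$, $7$, and $9$, our argument gives only $q(\PP)<0.414$; it does not decide whether a compact packing exists.

\begin{problem}
Is there a compact packing satisfying \eqref{eq:bounded} in dimension $5$, $6$, or $7$?
\end{problem}

The cutoff $q_0$ was chosen to keep the estimates short. In $\R^3$, filling the tetrahedral holes of a reference packing gives ratio $\sqrt{3/2}-1=0.2247\ldots$.

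\begin{problem}
Is there a compact packing of $\R^3$ with ratio strictly between $\sqrt{3/2}-1$ and $\sqrt2-1$?
\end{problem}

Our method depends on exact tangencies. It says nothing about the density of noncompact packings, either in the planar problems of~\cite{zhang} or for the radii $1$ and $\sqrt2-1$ in space~\cite{two}.

\appendix
\section{Dimensions ten and higher}\label{app:high}
For $d\ge10$, the bound on the ratio no longer excludes cliques of $d+2$ balls. We allow for them by applying Lemma~\ref{lem:extension}(i) to cycles instead of links. The bound on the ratio is then not needed.

\begin{proposition}\label{prop:high}
For $d\ge10$, no compact packing of $\R^d$ satisfies \eqref{eq:bounded}.
\end{proposition}
\begin{proof}
Choose $v$ with $2r_v>\sup_ur_u$. Order the finitely many balls tangent to $v$ by nonincreasing curvature. For a clique $F\ni v$, let $X_F$ be the complex of all cliques of balls that are tangent to all of $F$ and come after all of $F\setminus\{v\}$. We use chains modulo $2$. A \emph{cross cycle} is the fundamental cycle of a subcomplex isomorphic to the boundary of a cross-polytope.

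\smallskip\noindent
\emph{Claim.} If $3\le j\le d$ and $|F|=d+1-j$, then every $(j-1)$-cycle of $X_F$ is homologous in $X_F$ to a sum of cross cycles.
\smallskip

Let $j=3$. By Lemma~\ref{lem:angle}, the vertices of $X_F$ give directions in $\R^3$ whose mutual angles exceed $\arccos(1/8)>82\dg$. Among any seven directions, two form an angle below $78\dg$~\cite{sw}. So $X_F$ has at most six vertices. In a clique complex, a vertex with at most three neighbors can be removed from a $2$-cycle by adding a boundary, since its link has no first homology. A vertex adjacent to all the others makes the complex a cone. After successive removals, the only remaining case has six vertices of degree four. This is an octahedron.

Assume the claim for $j$. Let $|F|=d-j$, let $Z$ be a nonzero $j$-cycle of $X_F$, and let $w$ be its first vertex. Write $Z=w*Z_w+Z'$, where $Z'$ does not involve $w$. Then $Z_w$ is a cycle of $X_{F\cup\{w\}}$. Hence $Z_w=C_1+\dots+C_l+\partial W$ for distinct cross cycles $C_i$ and a chain $W$ of that complex. After adding $\partial(w*W)$ to $Z$, we may assume that $Z_w=C_1+\dots+C_l$.

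Two distinct $C_i$ share no top-dimensional simplex. Indeed, such a simplex together with $F\cup\{w\}$ is a clique $b_0,\dots,b_d$. The vector $m$ of Lemma~\ref{lem:cross} has norm $-1$ and product $-1$ with these vectors. Thus
\[
m=\frac{b_0+\dots+b_d}{d-1}\pm n,\qquad\ip nn=\frac2{d-1},
\]
with $n$ orthogonal to them. Distinct cross cycles correspond to opposite signs. For a vertex $b$ of the common simplex, the two partners $2m-b$ then have $e=8/(d-1)\in(0,1)$. This is impossible in a packing.

Suppose that $l\ge1$. Then $Z$ contains $w*S$ for every top-dimensional simplex $S$ of $C_1$. Since $\partial Z=0$, it also contains $z_S*S$ for some $z_S\ne w$. By Lemma~\ref{lem:extension}(i), one of these balls, $w'$, is tangent to all of $C_1$. Adding the cross cycle $w*C_1+w'*C_1$ removes $C_1$ from $Z_w$ and introduces no vertex earlier than $w$. Repeating this removes $w$ from $Z$. There are finitely many vertices, so the claim follows.

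Apply the claim with $F=\{v\}$. Let $u_z$ be the unit direction from $x_v$ to $x_z$. We have $a_z=1+k_z/k_v>3/2$, so \eqref{eq:model}, which holds in every dimension, shows that tangent balls have $u_z\cdot u_{z'}>0$. Normalized convex combinations of the $u_z$ therefore define a map $X_{\{v\}}\to S^{d-1}$. It is a homeomorphism on $\Lk(v)$, so this cycle has degree one modulo $2$.

On the other hand, let $z,z'$ be opposite vertices of a cross cycle. Every other vertex direction has positive product with both $u_z$ and $u_{z'}$. In particular, $u_z+u_{z'}\ne0$, and the whole image lies in the open hemisphere about this vector. Every cross cycle thus has degree zero, which contradicts the claim.
\end{proof}

\end{document}
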